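# Integral chains and cochains as fully faithful models of homotopy types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that singular chains embed the ∞-category of all homotopy types fully faithfully into flat simplicial cocommutative coalgebras over an explicit ring of algebraic numbers, localized at the cobar equivalences. No finiteness, nilpotence or connectivity is assumed, and the spaces are not localized. This gives an algebraic description of all equivariant function spaces, for every topological group. It also proves the conjecture of Rivera, Wierstra and Zeinalian, for flat coalgebras, that the simplicial coalgebra of integral chains determines the homotopy type. Finally, we determine all commutative rings Λ for which the $E_\infty$-algebra of Λ-cochains is a fully faithful invariant of finite type nilpotent spaces, and we show that such rings exist.

## 1. Introduction

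Brown, Golasiński, Porter and Tonks [BGPT] describe the equivariant function space $\mathrm{Map}_G(X,Y)$, for any topological group $G$, as a space of coherent transformations between algebraic diagrams on the orbit category. Their theorem requires $Y$ to be the classifying space of a diagram of crossed complexes. In particular, the universal covers of its fixed sets must be products of Eilenberg–Mac Lane spaces. The problem behind their work goes back to J. H. C. Whitehead: describe *all* homotopy types and *all* maps by chain-level algebra. Even for the trivial group, the available answers are restricted.

### Previous results

**Coalgebras.** Goerss [Go] proved that simplicial chains over an algebraically closed field $k$ are fully faithful on $k$-local spaces. Raptis [Ra] asked for an integral version. Raptis and Rivera [RR] incorporated the fundamental group using the cobar construction, still over a field. An equivariant version over fields is in [MR].

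Rivera, Wierstra and Zeinalian [RWZ] conjectured that two reduced Kan complexes are homotopy equivalent if and only if their simplicial coalgebras of integral chains are joined by a zigzag of cobar quasi-isomorphisms. They proved this for zigzags of projective coalgebras when the universal covers have finite type.

A preprint of Stelzer [Ste] states a version of Goerss's theorem for $H\mathbb Z$-local spaces and pointed integral coalgebras. Its argument uses a splitting of the span of the group-like elements, which is unavailable when distinct group-like elements are congruent modulo a prime (see §3).

Spaces have also been described as coalgebras for comonads that are themselves defined through spaces [BH, Str].

**Cochains.** Mandell proved that $E_\infty$-cochains over $\overline{\mathbb F}_p$ are fully faithful on $p$-complete nilpotent spaces of finite $p$-type [M1]. Further $p$-adic results are in [BB, BS]. Over $\mathbb Z$, cochains are faithful but not full [M2, To]. The known fully faithful integral cochain models add structure, either Frobenius trivializations [Yu] or binomial operations [Ho, An]. They also require finiteness and nilpotence.

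### New results

Let $K$ be an algebraic extension of $\mathbb Q$. For each prime $p$, fix one extension $|\cdot|_p$ of the $p$-adic absolute value to $K$, and put
$$R=\{x\in K:\ |x|_p\le 1\text{ for all }p\}.$$
Let $\mathcal C_R$ be the category of simplicial cocommutative counital $R$-coalgebras $C$ such that:

- each $C_n$ is flat over $R$;
- $C_0$ has a basis of group-like elements, called vertices;
- each $C_n\otimes_RK$ is pointed, that is, its simple subcoalgebras are one-dimensional.

There are two main cases. If $K=\overline{\mathbb Q}$, the third condition is automatic. If $K=\mathbb Q$, then $R=\mathbb Z$.

A map in $\mathcal C_R$ is a *weak equivalence* if it induces a quasi-equivalence of cobar dg categories (§2). For coalgebras with one vertex, these are the $\Omega$-quasi-isomorphisms of [RWZ]. Write $L\mathcal C_R$ for the ∞-categorical localization, and $\mathcal S$ for the ∞-category of spaces.

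**Theorem A.** *The chain functor $X\mapsto R[X]$ on Kan complexes induces a fully faithful functor $\mathcal S\to L\mathcal C_R$. That is, for all Kan complexes $X$ and $Y$,*
$$\mathrm{Map}(X,Y)\xrightarrow{\ \simeq\ }\mathrm{Map}_{L\mathcal C_R}(R[X],R[Y]).$$

Let $\mathcal O_G$ be the orbit ∞-category of a topological group $G$. A $G$-space $X$ gives a diagram $R_G[X]:G/H\mapsto R[\mathrm{Sing}\,X^H]$.

**Corollary B.** *For every topological group $G$, every $G$-CW complex $X$ and every $G$-space $Y$,*
$$\mathrm{Map}_G(X,Y)\simeq \mathrm{Map}_{\mathrm{Fun}(\mathcal O_G^{op},\,L\mathcal C_R)}(R_G[X],R_G[Y]).$$

This has the form of the main theorem of [BGPT], with no restriction on the target.

**Corollary C.** *Reduced Kan complexes $X$ and $Y$ are homotopy equivalent if and only if $\mathbb Z[X]$ and $\mathbb Z[Y]$ are joined by a zigzag of $\Omega$-quasi-isomorphisms of connected, degreewise flat simplicial cocommutative $\mathbb Z$-coalgebras.*

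No pointedness is assumed in Corollary C. It is the conjecture of [RWZ], read for flat coalgebras. Flatness is the hypothesis under which [RWZ] establish the invariance properties of the cobar construction, and we make no claim about coalgebras with torsion.

The second theorem shows that Mandell's failure of fullness can be repaired just by changing the coefficient ring. Let $\mathcal N$ be the ∞-category of connected nilpotent spaces with degreewise finitely generated integral homology. Write $\Lambda^X$ for the $E_\infty$-$\Lambda$-algebra of cochains on $X$.

**Theorem D.** *For a commutative ring $\Lambda$, the functor $\mathcal N^{op}\to\mathrm{CAlg}_\Lambda$, $X\mapsto\Lambda^X$, is fully faithful if and only if both of the following hold.*

1. *For every prime $p$, the sequence $0\to\mathbb F_p\to\Lambda/p\xrightarrow{x\mapsto x-x^p}\Lambda/p\to0$ is exact.*
2. *$\mathrm{Hom}(\mathbb Q,\Lambda/\mathbb Z)=\mathrm{Ext}(\mathbb Q,\Lambda/\mathbb Z)=0$.*

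*There is a subring $\Lambda\subset\mathbb C$ with these properties.*

The proofs of the two theorems are independent. For Theorem A, we show that a coalgebra determines a set of points together with a congruence relation at each prime. These data are homotopy invariant, and Sullivan's arithmetic square reassembles them into a space.

## 2. Conventions

Localizations of large categories are formed in a larger universe.

Let $O_p\subset K$ be the valuation ring of $|\cdot|_p$, with maximal ideal $\mathfrak m_p$ and residue field $k_p$. Each element of $K$ lies in almost every $O_p$. Hence
$$R\otimes\mathbb Q=K,\qquad R\otimes\mathbb Z_{(p)}=O_p.$$
Torsion-free modules over valuation rings are flat, so an $R$-module $M$ is flat exactly when it is torsion-free as an abelian group. In that case $M=\bigcap_pM_{(p)}$ inside $M_K=M\otimes_RK$.

**The cobar construction.** We use its many-object form; compare [RZ, HL]. Let $C$ be a simplicial cocommutative coalgebra with a basis of vertices in degree zero. The first and last vertex maps decompose $C_n$ as $\bigoplus_{x,y}C_n(x,y)$.

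The dg category $\Omega C$ has the vertices as objects. It is generated by morphisms $[c]:x\to y$ of degree $n-1$, depending linearly on $c\in C_n(x,y)$, for $n\ge1$. The relations are $[s_0x]=1_x$ for vertices $x$, and $[s_ic]=0$ for $c$ of positive degree. With composition written from left to right and $\Delta c=\sum c'\otimes c''$, the differential is
$$d[c]=\sum_{0<i<n}(-1)^i\Big(\sum[c'_{0\ldots i}]\,[c''_{i\ldots n}]-[d_ic]\Big).$$
Subscripts denote front and back faces. If there is one vertex, replacing $[c]$ by $[c]-\varepsilon(c)$ for $c\in C_1$ identifies $\Omega C$ with Adams's cobar construction on the normalized chains.

The construction commutes with base change. Its morphism modules are direct sums of tensor products of summands of the $C_n$, so they are flat when $C$ is. A *quasi-equivalence* is a dg functor that is a quasi-isomorphism on all morphism complexes and essentially surjective on $H_0$.

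Let $\mathfrak C$ be the left adjoint of the homotopy coherent nerve. We use the following theorem of Rivera and Zeinalian [RZ, §§6–7].

> For a simplicial set $S$ and a commutative ring $k$, the dg category $\Omega k[S]$ is naturally quasi-isomorphic, by the identity on objects, to the dg category of $k$-chains on $\mathfrak CS$.

Thus $H_0\Omega k[S]=k[hS]$, where $hS$ is the homotopy category, and Joyal equivalences induce quasi-equivalences. Homotopy equivalences of Kan complexes are Joyal equivalences, so the functor in Theorem A is defined. For a Kan complex $Y$, the mapping spaces of $\mathfrak CY$ model the path spaces of $Y$ [L1, §2.2].

## 3. Congruences between group-like elements

In this section, a *coalgebra* is a flat cocommutative counital $R$-coalgebra $C$ with $C_K$ pointed.

Let $S$ be the set of group-like elements of $C_K$. Then $C_K$ is the direct sum of its irreducible components, one for each $g\in S$ [Sw, Theorem 8.0.5]. Applying the counit to each component gives a natural coalgebra retraction
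$$e:C_K\to K[S].$$

This retraction is the basis of Goerss's argument, but it need not be integral. For example, the dual of $\mathbb Z[t]/(t^2-pt)$ has two group-like elements. They are congruent modulo $p$ and span a subgroup of index $p$. We show that $e$ becomes $p$-integral once congruent elements are identified.

For a flat $R$-module $M$ and $x\in M_K$, put
$$\|x\|_p=\inf\{|\lambda|_p:\ \lambda\in K^\times,\ x\in\lambda M_{(p)}\}.$$
This is an ultrametric seminorm. It is not increased by $R$-linear maps, and $\|x\otimes y\|_p\le\|x\|_p\|y\|_p$. On a free module it is the maximum norm.

For $g,h\in S$, write $g\sim_ph$ if $\|g-h\|_p<1$. This is an equivalence relation, natural in $C$. Let $q_p:S\to S_p$ be the quotient map.

**Lemma 1.** *(a) $\|g\|_p=1$ for every $g\in S$. (b) $q_pe(C)\subset O_p[S_p]$.*

*Proof.* We omit $p$ from the norms. Choose a spherically complete valued extension $K'$ of $K$ with value group $\mathbb R_{>0}$ and valuation ring $O'$. The module $C\otimes_RO'$ defines a seminorm on $C_{K'}$.

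This seminorm extends the given one. Indeed, $\|x\|^{-1}$ is the supremum of $|\lambda|$ on the kernel $I$ of the map $K\to C_K/C_{(p)}$, $\lambda\mapsto\lambda x$. By flatness of $O'$, the corresponding kernel over $K'$ is $IO'$, which has the same supremum.

Let $A$ be the set of linear functionals $\varphi$ on $C_{K'}$ with $\varphi(C)\subset O'$. Equivalently, $|\varphi(x)|\le\|x\|$ for all $x$. It is an $O'$-algebra under convolution, with unit $\varepsilon$. Ingleton's Hahn–Banach theorem [In] says that, over a spherically complete field, a functional on a subspace that is dominated by an ultrametric seminorm extends with the same bound. So if $|\lambda|\le\|x\|$, some $\varphi\in A$ has $\varphi(x)=\lambda$.

(a) We have $\|g\|\ge|\varepsilon(g)|=1$. Choose $\varphi\in A$ with $|\varphi(g)|=\|g\|$. Then $\|g\|^2=|\varphi^2(g)|\le\|g\|$.

(b) Fix $x\in C$ and an equivalence class $T\subset S$. Let $\chi$ be the functional giving the coefficient of $T$ in $q_pe$. We must show that $|\chi(x)|\le1$.

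Choose a subcoalgebra $D\subset C_K$ of finite dimension $n$ containing $x$. The dual of $D_{K'}$ is a product of local algebras indexed by $S\cap D$. The restriction of $\chi$ is the idempotent supported on $T\cap D$. We may therefore assume that there is some $g\in T\cap D$.

For $h\in(S\cap D)\setminus T$ we have $\|g-h\|=1$. Choose $\varphi_h\in A$ with $\varphi_h(g-h)=1$. By (a),
$$\psi=\prod_h\big(\varphi_h-\varphi_h(h)\varepsilon\big)$$
lies in $A$. It vanishes on $(S\cap D)\setminus T$, and $\psi(g)=1$. For $g'\in T$ we have $|\psi(g')-1|\le\|g'-g\|<1$, so $\psi(g')$ is a unit. Hence
$$\theta=\prod_{g'\in T\cap D}\big(1-\psi/\psi(g')\big)$$
lies in $A$. It equals $0$ on $T\cap D$ and $1$ on the rest of $S\cap D$.

Nilpotent elements of the dual of $D_{K'}$ have vanishing $n$th power. So $(1-\theta^n)^n\in A$ restricts to $\chi$ on $D$, and $|\chi(x)|\le1$. ∎

A *congruence diagram* $A=(S;S_p)$ is a set $S$ with a surjection $q_p:S\to S_p$ for each prime $p$. We have constructed a functor $U$ from coalgebras to congruence diagrams. In the other direction, put
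$$V(A)=\{x\in K[S]:\ q_p(x)\in O_p[S_p]\text{ for all }p\}.$$

**Lemma 2.** *$V(A)$ is a coalgebra containing $R[S]$, and naturally*
$$V(A)_K=K[S],\qquad V(A)/p\cong(O_p/p)[S_p],\qquad UV(A)=A.$$
*The map $e$ defines a natural coalgebra map $\eta:C\to VU(C)$, which is the identity when $C=V(A)$.*

*Proof.* An element of $K[S]$ satisfies the defining condition at almost all primes. Clearing denominators gives $V(A)_K=K[S]$ and
$$V(A)_{(p)}=q_p^{-1}(O_p[S_p])\cong O_p[S_p]\oplus\ker q_p.$$
Here $\ker q_p$ is a $K$-vector space. This gives the formula modulo $p$. It also shows that $(V(A)\otimes V(A))_{(p)}$ is the full preimage of $O_p[S_p\times S_p]$ in $K[S\times S]$. Intersecting over all $p$, we see that the diagonal and counit of $K[S]$ restrict to $V(A)$.

By the same decomposition, $\|x\|_p$ is the maximum norm of $q_p(x)$. So $g\sim_ph$ exactly when $q_pg=q_ph$, which gives $UV(A)=A$. The last assertion follows from Lemma 1(b). ∎

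Let $\mathcal D$ be the category of simplicial congruence diagrams in which every $q_p$ is bijective on vertices. Applying $U$ and $V$ degreewise gives functors
$$U:\mathcal C_R\to\mathcal D,\qquad V:\mathcal D\to\mathcal C_R.$$
A simplicial set $X$ gives the constant diagram $cX=(X;X)$, and $V(cX)=R[X]$.

## 4. Homotopy invariance

For a field $F$, call a map $g$ of simplicial sets a *cobar $F$-equivalence* if $\Omega F[g]$ is a quasi-equivalence.

**Proposition 3.** *Let $f:C\to C'$ be a weak equivalence in $\mathcal C_R$, and write $U(f)=(g;g_p):(S;S_p)\to(S';S'_p)$. Then $g$ is a cobar $K$-equivalence, and each $g_p$ is a cobar $k_p$-equivalence.*

*Proof.* The maps $e$ and $q_pe$ give natural functors $\Omega C'\to\Omega K[S']$ and $\Omega C'\to\Omega k_p[S'_p]$. They are the identity on objects and carry isomorphisms in $H_0$ to isomorphisms. So essential surjectivity passes from $f$ to $g$ and $g_p$.

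Fix vertices $x,y$ of $C$. Let $N(f)$ be the cone of $\Omega C(x,y)\to\Omega C'(fx,fy)$, and use the same notation for the other maps. Then $N=N(f)$ is an acyclic complex of flat modules. The complex $N(K[g])$ is a retract of $N_K$, so it is acyclic. This proves the assertion about $g$.

Now fix $p$. Put $P=N(\mathbb Z[g])$ and $\bar P=N(\mathbb Z[g_p])$. These are complexes of free abelian groups, and the map $q:P\to\bar P$ is surjective. The inclusion of the group-like elements and the map $q_pe$ induce chain maps
$$P\xrightarrow{\ i\ }N_K\xrightarrow{\ j\ }\bar P\otimes K,\qquad ji=q.$$
They have the following properties.

1. The map $j$ does not increase seminorms, by Lemma 1(b).
2. We have $\|iz\|\le1$ for every $z\in P$, by Lemma 1(a).
3. If $qz\in p\bar P$, then $\|iz\|<1$.
4. A cycle of $N_K$ of seminorm less than $r$ is the boundary of an element of seminorm less than $r$.

For (3), compare presentations. The kernel of $\Omega\mathbb Z[S]\to\Omega\mathbb Z[S_p]$ is the ideal generated by the differences $[\sigma]-[\tau]$ with $\sigma\sim_p\tau$, and likewise for $S'$. These differences have seminorm less than $1$. Since $z\in pP+\ker q$, the claim follows. Property (4) holds because each complex $\lambda N_{(p)}$ is acyclic.

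Let $z\in P$ be such that $qz$ is a cycle modulo $p$. By (3) and (4), there is $w\in N_K$ with $dw=d(iz)$ and $\|w\|<1$. Then $iz-w$ is a cycle of seminorm at most $1$. Therefore
$$u=qz-jw$$
is a cycle of $\bar P\otimes O_p$, congruent to $qz$ modulo $\mathfrak m_p$. By (4) and (1), for every $r>1$ it is the boundary of an element of $\bar P\otimes K$ of norm less than $r$.

We claim that $u$ is a boundary in $\bar P\otimes O_p$. If the valuation is discrete, take $r$ close to $1$. Otherwise, the preceding statement shows that the class of $u$ is annihilated by $\mathfrak m_p$. It lies in
$$H_*(\bar P\otimes O_p)=H_*(\bar P)\otimes O_p,$$
which is a filtered union of finite sums of modules $O_p$ and $O_p/p^a$. For a nondiscrete valuation, none of these has a nonzero element annihilated by $\mathfrak m_p$. This proves the claim.

Thus $qz$ is a boundary in $\bar P\otimes k_p$. Such cycles span $H_*(\bar P\otimes k_p)=H_*(\bar P/p)\otimes_{\mathbb F_p}k_p$. So $N(k_p[g_p])$ is acyclic. ∎

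**Lemma 4.** *Let $a=(g;g_p)$ be a map in $\mathcal D$. If $\Omega K[g]$ and all $\Omega k_p[g_p]$ are quasi-isomorphisms on morphism complexes, then so is $\Omega V(a)$.*

*Proof.* Each cone $N(V(a))$ is a complex of torsion-free abelian groups. By Lemma 2, it is acyclic rationally and modulo every prime. Hence it is acyclic. ∎

Call a map $a$ in $\mathcal D$ a *weak equivalence* if $V(a)$ is one. We obtain a necessary condition and a sufficient condition.

- **(N)** If $(g;g_p)$ is a weak equivalence, then $g$ is a cobar $K$-equivalence and each $g_p$ is a cobar $k_p$-equivalence.
- **(S)** If $g$ is a Joyal equivalence and each $\mathfrak C(g_p)$ is an $\mathbb F_p$-homology isomorphism on mapping spaces, then $(g;g_p)$ is a weak equivalence.

Statement (N) is Proposition 3 together with $UV=\mathrm{id}$. Statement (S) follows from Lemma 4, with essential surjectivity supplied by the inclusion $R[S']\subset V(S';S'_p)$.

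**Proposition 5.** *The functor $V:L\mathcal D\to L\mathcal C_R$ is fully faithful.*

*Proof.* Let $f$ be a weak equivalence in $\mathcal C_R$. By Proposition 3 and Lemma 4, $\Omega VU(f)$ is a quasi-isomorphism on morphism complexes. It is essentially surjective because $\eta$ is the identity on vertices. So $U$ preserves weak equivalences, and $U$, $V$ and $\eta$ all descend to the localizations.

There, $UV=\mathrm{id}$, and $\eta$ is an equivalence on objects $V(A)$. Hence $U$ gives an inverse to the map $\mathrm{Map}(A,B)\to\mathrm{Map}(VA,VB)$. ∎

## 5. Proof of Theorem A

It remains to show that $c:\mathcal S\to L\mathcal D$ is fully faithful.

Write $\Pi Y$ for the fundamental groupoid of a space $Y$, regarded as its 1-truncation. The homotopy fibres $\widetilde Y_y$ of $Y\to\Pi Y$ are the universal covers of the components of $Y$.

**Lemma 6.** *Let $g:S\to S'$ be a cobar $F$-equivalence. Let $Z$ be a Kan complex whose universal covers are local for $F$-homology. Then $\mathrm{Map}(S',Z)\to\mathrm{Map}(S,Z)$ is a weak equivalence.*

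*Proof.* The functor $F[hS]\to F[hS']$ is an equivalence, so $hS\to hS'$ is fully faithful. Each vertex $y$ of $S'$ is isomorphic in $F[hS']$ to some $gx$. Expand the resulting factorization of $1_y$ in the bases of morphisms. Some term must equal $1_y$, so $y$ is a retract of $gx$ in $hS'$.

It follows that restriction $\mathrm{Fun}(hS',\mathrm{Set})\to\mathrm{Fun}(hS,\mathrm{Set})$ is an equivalence. Moreover, suppose that a functor on $hS'$ inverts the morphisms of $hS$. It sends their idempotents to identities, so it inverts the retractions just found, and hence all morphisms. Thus $S$ and $S'$ have equivalent categories of covering spaces, and $\Pi S\simeq\Pi S'$.

A covering of $S'$ with monodromy $\mu:hS'\to\mathrm{Set}$ is the homotopy colimit of $\mu$ over $\mathfrak CS'$ [L1, 3.3.4.6 and 4.2.4.1]. By the bar construction, its $F$-chains are the derived tensor product of $F[\mu]$ and the constant module $F$ over the dg category of chains on $\mathfrak CS'$. Derived tensor products are invariant under restriction along quasi-equivalences. Hence $g$ induces $F$-homology isomorphisms on universal covers.

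Finally, the fibre of $\mathrm{Map}(S,Z)\to\mathrm{Map}(\Pi S,\Pi Z)$ over $\phi$ is
$$\lim_{x\in\Pi S}\mathrm{Map}(\widetilde S_x,\widetilde Z_{\phi x}).$$
So $g$ induces equivalences on the base and on all fibres. ∎

Let $E^n$ be the nerve of the contractible groupoid on $\{0,\dots,n\}$. For simplicial sets, put $M(S,T)=\mathrm{Hom}(S\times E^\bullet,T)$. For Kan complexes $T$ this is a standard model of $\mathrm{Map}(S,T)$, and it sends Kan fibrations in $T$ to Kan fibrations [JT, §1].

For $A,B\in\mathcal D$, similarly put
$$M(A,B)=\mathrm{Hom}_{\mathcal D}(A\times cE^\bullet,B).$$
Projections $S\times E^n\to S$ are Joyal equivalences. So $A\times cE^n\to A$ is a weak equivalence by (S), and we obtain a natural map
$$\gamma:M(A,B)\to\big|\mathrm{Map}_{L\mathcal D}(A\times cE^\bullet,B)\big|\simeq\mathrm{Map}_{L\mathcal D}(A,B).$$

**Lemma 7.** *If $M(-,B)$ inverts weak equivalences, then $\gamma$ is an equivalence for all $A$.*

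*Proof.* We use the singular construction of [MV, §2.3]. Call a presheaf of spaces on $\mathcal D$ *local* if it inverts weak equivalences. The local reflection of the representable presheaf $h_B$ is $\mathrm{Map}_{L\mathcal D}(-,B)$.

The projection $\mathcal F\times h_{cE^1}\to\mathcal F$ is a local equivalence for representable $\mathcal F$, and hence, by colimits, for all $\mathcal F$. Thus $E^1$-homotopy equivalences of presheaves are local equivalences.

A contraction $E^n\times E^1\to E^n$ shows that $h_B\to\mathrm{Hom}(-\times cE^n,B)$ is such a homotopy equivalence. Taking the colimit over $n$, we find that $h_B\to M(-,B)$ is a local equivalence. Its target is local by hypothesis, so it is the local reflection. ∎

**Proposition 8.** *For every Kan complex $Y$, there is a weak equivalence $cY\to Y^\natural$ in $\mathcal D$ such that:*

*(a) $M(-,Y^\natural)$ inverts weak equivalences;*

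*(b) $M(cX,cY)\to M(cX,Y^\natural)$ is a weak equivalence for all $X$.*

*Proof.* Let $Y\to Y_p$ and $Y\to Y_{\mathbb Q}$ be the fibrewise $p$-completion and rationalization over $\Pi Y$, modelled by Kan complexes. They preserve the fundamental groupoid and localize the universal covers. Completion of simply connected spaces commutes with looping [BK, Ch. VI]. So $Y\to Y_p$ is an $\mathbb F_p$-homology isomorphism on path spaces.

Put $Z=\prod_pY_p$. Factor $Y\to Z$ as a trivial cofibration $Y\to Y'$ followed by a Kan fibration $Y'\to Z$. Each map $Y'\to Y_p$ is a Kan fibration inducing an equivalence of fundamental groupoids. Its fibres are therefore nonempty and connected.

Let $Y'_p$ be the simplicial set whose simplices are simplices of $Y_p$ together with lifts of their vertices to $Y'$. Then $Y'_p\to Y_p$ is a trivial fibration, and $Y'\to Y'_p$ is bijective on vertices.

The map $Y'\to Y'_p$ is also surjective. Given a simplex of $Y_p$ with lifted vertices, connectedness of the fibres lets us lift each edge $(i,i+1)$ with the prescribed endpoints. The lift extends to the whole simplex because the inclusion of the spine is anodyne.

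Thus $Y^\natural=(Y';Y'_p)$ belongs to $\mathcal D$. The map $cY\to Y^\natural$ is a weak equivalence by (S).

Let $A=(S;S_p)\in\mathcal D$. Since $S\to S_p$ is bijective on vertices, a map $A\to Y^\natural$ is the same as a compatible family of maps $S\to Y'$ and $S_p\to Y_p$. Hence
$$M(A,Y^\natural)=M(S,Y')\times_{M(S,Z)}\prod_pM(S_p,Y_p).\tag{1}$$
This is a homotopy pullback, because $Y'\to Z$ is a fibration. For $A=cX$ it equals $M(X,Y')$, which proves (b).

Let $Z_{\mathbb Q}$ be the fibrewise rationalization of $Z$ over $\Pi Z$. We claim that the square
$$\begin{array}{ccc}Y&\longrightarrow&Z\\ \downarrow&&\downarrow\\ Y_{\mathbb Q}&\longrightarrow&Z_{\mathbb Q}\end{array}$$
is homotopy cartesian. Its vertical maps are equivalences on fundamental groupoids, so their fibres can be computed on universal covers. There the claim is the arithmetic square
$$\widetilde Y\simeq\widetilde Y_{\mathbb Q}\times^h_{(\prod_p\widetilde Y^\wedge_p)_{\mathbb Q}}\prod_p\widetilde Y^\wedge_p,$$
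which holds for every simply connected space, without a finite type hypothesis [DDK].

Substituting in (1) gives, naturally in $A$,
$$M(A,Y^\natural)\simeq\mathrm{Map}(S,Y_{\mathbb Q})\times^h_{\mathrm{Map}(S,Z_{\mathbb Q})}\prod_p\mathrm{Map}(S_p,Y_p).$$
By (N) and Lemma 6, each of the three terms inverts weak equivalences in $A$. This proves (a). ∎

**Proof of Theorem A.** Consider the commutative square
$$\begin{array}{ccc}M(cX,cY)&\xrightarrow{\ \gamma\ }&\mathrm{Map}_{L\mathcal D}(cX,cY)\\ \downarrow&&\downarrow\\ M(cX,Y^\natural)&\xrightarrow{\ \gamma\ }&\mathrm{Map}_{L\mathcal D}(cX,Y^\natural).\end{array}$$
The vertical maps are equivalences by Proposition 8. The bottom map is one by Lemma 7. So the top map is an equivalence.

Its source is $M(X,Y)\simeq\mathrm{Map}(X,Y)$. It is the map induced by $c$, because $c$ commutes with products with $E^\bullet$. Thus $c$ is fully faithful. By Proposition 5, so is $Vc=R[-]$. ∎

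**Proof of Corollary B.** Elmendorf's theorem [El], in its form for arbitrary topological groups [DK], identifies $\mathrm{Map}_G(X,Y)$ with the mapping space between the fixed point diagrams in $\mathrm{Fun}(\mathcal O_G^{op},\mathcal S)$. A fully faithful functor induces a fully faithful functor on diagram categories. Apply Theorem A. ∎

**Proof of Corollary C.** A homotopy equivalence of reduced Kan complexes induces an $\Omega$-quasi-isomorphism, by §2.

Conversely, take $K=\overline{\mathbb Q}$ and tensor the given zigzag with $R$. Cocommutative coalgebras over an algebraically closed field are pointed, and $R$ is flat over $\mathbb Z$. We therefore obtain a zigzag of weak equivalences in $\mathcal C_R$ between $R[X]$ and $R[Y]$. By Theorem A, $X\simeq Y$. ∎

## 6. The criterion for cochains

We now prove the criterion in Theorem D. We fracture the coefficient ring, following [M2, To]. In this section tensor products are derived, and we grade homologically.

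We use three standard facts.

- **(E1)** Integral cochains send homotopy pullbacks of finite type spaces over a simply connected base to pushouts of $E_\infty$-algebras. This is the Eilenberg–Moore theorem.
- **(E2)** For $n\ge1$, the algebra $\mathbb Q^{K(\mathbb Z,n)}$ is free on its fundamental class, and $\mathbb F_p^{K(\mathbb Z,n)}\simeq\operatorname{colim}_j\mathbb F_p^{K(\mathbb Z/p^j,n)}$. These follow from the calculations of Cartan and Serre.
- **(E3)** The algebra $\mathbb F_p^{K(\mathbb Z/p,n)}$ is obtained from the free $E_\infty$-algebra on its fundamental class $x$ by attaching one cell killing $x-P^0x$ ([M1, §6], [L3, Theorem 2.2.17]). The operation $P^0$ is stable. It acts as Frobenius on $\pi_0$ and as zero on $\pi_i$ for $i>0$.

For $B\in\mathrm{CAlg}_{\mathbb Z}$ and $Y\in\mathcal N$, put
$$T_B(Y)=\mathrm{Map}_{\mathrm{CAlg}_{\mathbb Z}}(\mathbb Z^Y,B).$$
We have $\Lambda^Y\simeq\Lambda\otimes\mathbb Z^Y$ by finite type, and $\Lambda^X=\lim_X\Lambda$. Therefore
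$$\mathrm{Map}_{\mathrm{CAlg}_\Lambda}(\Lambda^Y,\Lambda^X)\simeq\mathrm{Map}(X,T_\Lambda Y).$$
So full faithfulness means that the unit $Y\to T_\Lambda Y$ is an equivalence for all $Y\in\mathcal N$. In that case cochains compute $\mathrm{Map}(X,Y)$ for every space $X$.

**Step 1: reduction to one spectrum.** Each $Y\in\mathcal N$ is the limit of a tower of principal fibrations with fibres $K(\pi,n)$, where $\pi$ is finitely generated abelian and $n\ge1$. The connectivity of the maps from $Y$ to the stages tends to infinity, so $\mathbb Z^Y$ is the colimit of the cochains of the stages. Hence $T_B$ preserves this limit. By (E1), it also preserves the pullbacks defining the fibrations.

Each $K(\pi,n)$ is the fibre of a map between finite products of copies of $K(\mathbb Z,n+1)$. So it suffices to test the unit on the spaces $K(\mathbb Z,n)$.

By (E1), the spaces $T_B(K(\mathbb Z,n))$ form a spectrum $H(B)$, and the spaces $T_B(K(\mathbb Z/m,n))$ form $H(B)/m$. The functor $H$ preserves limits. There are natural maps
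$$\mathbb Z\to H(B)\to B$$
whose composite is the unit of $B$. The first comes from $Y\to T_BY$. The second evaluates on fundamental classes. It is compatible with looping because it is a case of the map $T_B(\Omega^\infty M)\to\Omega^\infty(M\otimes B)$, natural in the 1-connective perfect complex $M$, that is induced by $\mathbb Z[\Omega^\infty M]\to M$.

Thus cochains over $\Lambda$ are fully faithful exactly when $\mathbb Z\to H(\Lambda)$ is an equivalence.

**Step 2: rational and mod $p$ coefficients.** If $B$ is a $\mathbb Q$-algebra, then $H(B)\simeq B$ by (E2).

Let $B$ be a connective $\mathbb F_p$-algebra. By (E2), $H(B)\simeq\lim_jH(B)/p^j$, so $H(B)$ is $p$-complete. By (E3), $T_B(K(\mathbb Z/p,n))$ is the fibre of $1-P^0$ on $\Omega^\infty\Sigma^nB$. Writing $\varphi$ for Frobenius on $\pi_0B$, we obtain
$$\pi_i(H(B)/p)=\begin{cases}\ker(1-\varphi)&i=0,\\ \operatorname{coker}(1-\varphi)&i=-1,\\ 0&\text{otherwise.}\end{cases}\tag{2}$$
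In particular, $H$ inverts any map of connective $\mathbb F_p$-algebras that is an isomorphism on $\pi_0$.

**Step 3: complete coefficients.** Fix $p$ and put $\Lambda_j=\Lambda\otimes\mathbb Z/p^j$. The square-zero extension $\mathbb Z/p^{j+1}\to\mathbb Z/p^j$ is a pullback of the unit map $\mathbb F_p\to\mathbb F_p\oplus\Sigma\mathbb F_p$ [L2, §7.4.1]. Hence $\Lambda_{j+1}\to\Lambda_j$ is a pullback of $\Lambda_1\to\Lambda_1\oplus\Sigma\Lambda_1$, which $H$ inverts by Step 2.

So $H(\Lambda_j)\simeq H(\Lambda_1)$ for all $j$. For the derived profinite completion $\widehat\Lambda$, this gives
$$H(\widehat\Lambda)\simeq\prod_pH(\Lambda\otimes\mathbb F_p).\tag{3}$$

**Step 4: fracture.** Apply $H$ to the pullback $\Lambda\simeq\widehat\Lambda\times_{\widehat\Lambda\otimes\mathbb Q}(\Lambda\otimes\mathbb Q)$. Since $H(B)\simeq B$ for the two rational terms, the square
$$\begin{array}{ccc}H(\Lambda)&\longrightarrow&H(\widehat\Lambda)\\ \downarrow&&\downarrow\\ \Lambda&\longrightarrow&\widehat\Lambda\end{array}$$
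is cartesian.

The two spectra on the right are products of $p$-complete spectra. They are therefore killed by the function spectrum functor $\mathrm{map}(\mathbb Q,-)$. Also, the bottom map is an equivalence modulo every prime. With (3), we conclude that
$$\mathrm{map}(\mathbb Q,H(\Lambda))\simeq\mathrm{map}(\mathbb Q,\Lambda),\qquad H(\Lambda)/p\simeq H(\Lambda\otimes\mathbb F_p)/p.$$

A spectrum that vanishes modulo every prime is rational, and a rational spectrum killed by $\mathrm{map}(\mathbb Q,-)$ is zero. So $\mathbb Z\to H(\Lambda)$ is an equivalence exactly when it is one modulo every prime and after applying $\mathrm{map}(\mathbb Q,-)$.

By (2), the first requirement is condition 1 of Theorem D. It implies that $\mathbb Z\to\Lambda$ is injective. The second requirement then says that $\mathrm{RHom}(\mathbb Q,\Lambda/\mathbb Z)=0$, which is condition 2. This proves the criterion. ∎

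## 7. A ring satisfying the criterion

Let $W=\prod_pW(\overline{\mathbb F}_p)$ be the product of the rings of Witt vectors. Let $\sigma$ be its componentwise Frobenius automorphism, whose fixed ring is $\widehat{\mathbb Z}$. Put
$$W_{\mathbb Q}=W\otimes\mathbb Q\subset\prod_pF_p,\qquad F_p=W(\overline{\mathbb F}_p)[1/p].$$
The fixed ring of $\sigma$ on $W_{\mathbb Q}$ is $\mathbb A=\widehat{\mathbb Z}\otimes\mathbb Q$. The rings $W_{\mathbb Q}$ and $\mathbb Z_p$ have cardinality $\mathfrak c=2^{\aleph_0}$.

**Lemma 9.** *There is a $\mathbb Q$-subalgebra $B\subset W_{\mathbb Q}$ such that*
$$B\cap\mathbb A=\mathbb Q,\qquad B+\mathbb A=W_{\mathbb Q},$$
*and the projection $B\to F_2$ is injective.*

*Proof.* Call a $\mathbb Q$-subalgebra *good* if it meets $\mathbb A$ in $\mathbb Q$ and injects into $F_2$. Let $B$ be good with $|B|<\mathfrak c$, and let $y\in W_{\mathbb Q}\setminus(B+\mathbb A)$. We show that $B[y+a]$ is good for some $a\in\widehat{\mathbb Z}$.

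Let $D$ be the subring generated by $B$, $\sigma B$, $y$ and $\sigma y$. It has cardinality less than $\mathfrak c$. For each $p$, choose $a_p\in\mathbb Z_p$ transcendental over the image of $D$ in $F_p$, and put $a=(a_p)$.

A nonzero polynomial over $D$ has nonzero image over some $F_p$, so it does not vanish at $a$. Also, the image of $y+a$ in $F_2$ is transcendental over $B$. So $B[y+a]$ injects into $F_2$.

Suppose that $f\in B[t]$ and $f(y+a)\in\mathbb A$. Since $\sigma a=a$, the polynomial
$$f(y+t)-f^\sigma(\sigma y+t)\in D[t]$$
vanishes at $a$, and hence is zero. Thus all coefficients of $f(y+t)$ lie in $\mathbb A$.

Suppose that $f=b_nt^n+b_{n-1}t^{n-1}+\cdots$ has degree $n\ge1$. The leading coefficient gives $b_n\in B\cap\mathbb A=\mathbb Q$. The next coefficient gives $nb_ny+b_{n-1}\in\mathbb A$. Then $y\in B+\mathbb A$, a contradiction. So $f$ is constant, and its value lies in $B\cap\mathbb A=\mathbb Q$. Hence $B[y+a]$ is good.

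Now enumerate $W_{\mathbb Q}$ as $(y_\alpha)_{\alpha<\mathfrak c}$ and start with $B_0=\mathbb Q$. At successor stages, use the step above, if necessary, to arrange that $y_\alpha\in B_{\alpha+1}+\mathbb A$. At limit stages, take unions. Each $B_\alpha$ is good and has cardinality at most $\max(\aleph_0,|\alpha|)<\mathfrak c$. The union of the $B_\alpha$ is the required algebra. ∎

**End of the proof of Theorem D.** Put $\Lambda=B\cap W$. Then $\Lambda\cap\widehat{\mathbb Z}=\mathbb Q\cap\widehat{\mathbb Z}=\mathbb Z$. Since $\mathbb A=\mathbb Q+\widehat{\mathbb Z}$, we have $B+\widehat{\mathbb Z}=W_{\mathbb Q}$, and so $\Lambda+\widehat{\mathbb Z}=W$. It follows that
$$W/\Lambda\cong\widehat{\mathbb Z}/\mathbb Z,\qquad\Lambda/\mathbb Z\cong W/\widehat{\mathbb Z}.$$

The first group is uniquely divisible. So $\Lambda/p\cong W/p=\overline{\mathbb F}_p$, which gives condition 1.

Both $W$ and $\widehat{\mathbb Z}$ are killed by $\mathrm{RHom}(\mathbb Q,-)$, so their quotient is too. This gives condition 2.

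Finally, $\Lambda$ embeds in $F_2$, a field of characteristic zero and cardinality $\mathfrak c$. It therefore embeds in $\mathbb C$. ∎

**Remark.** No countable ring satisfies the criterion. Condition 1 forces $(\Lambda/\mathbb Z)/p\ne0$ for every $p$. Condition 2 makes $\Lambda/\mathbb Z$ the product of its derived $p$-completions, so it surjects onto $\prod_p(\Lambda/\mathbb Z)/p$. The ring constructed above therefore has the smallest possible cardinality.

## References

- [An] B. Antieau, *Spherical Witt vectors and integral models for spaces*, arXiv:2308.07288.
- [BB] T. Bachmann, R. Burklund, *$E_\infty$-coalgebras and $p$-adic homotopy theory*, arXiv:2402.15850.
- [BGPT] R. Brown, M. Golasiński, T. Porter, A. Tonks, *Spaces of maps into classifying spaces for equivariant crossed complexes, II: The general topological group case*, K-Theory 23 (2001).
- [BH] J. Blomquist, J. Harper, *Integral chains and Bousfield–Kan completion*, Homology Homotopy Appl. 21 (2019).
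- [BK] A. K. Bousfield, D. M. Kan, *Homotopy limits, completions and localizations*, Lecture Notes in Math. 304, 1972.
- [BS] R. Burklund, V. Subramanian, *Fixed points via tilting*, arXiv:2611.01985.
- [DDK] E. Dror, W. G. Dwyer, D. M. Kan, *An arithmetic square for virtually nilpotent spaces*, Illinois J. Math. 21 (1977).
- [DK] W. G. Dwyer, D. M. Kan, *Singular functors and realization functors*, Indag. Math. 46 (1984).
- [El] A. Elmendorf, *Systems of fixed point sets*, Trans. Amer. Math. Soc. 277 (1983).
- [Go] P. Goerss, *Simplicial chains over a field and $p$-local homotopy theory*, Math. Z. 220 (1995).
- [HL] J. Holstein, A. Lazarev, *Categorical Koszul duality*, arXiv:2006.01705.
- [Ho] G. Horel, *Binomial rings and homotopy theory*, arXiv:2211.02349.
- [In] A. W. Ingleton, *The Hahn–Banach theorem for non-Archimedean-valued fields*, Proc. Cambridge Philos. Soc. 48 (1952).
- [JT] A. Joyal, M. Tierney, *Quasi-categories vs Segal spaces*, Contemp. Math. 431 (2007).
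- [L1] J. Lurie, *Higher Topos Theory*, Princeton University Press, 2009.
- [L2] J. Lurie, *Higher Algebra*, 2017.
- [L3] J. Lurie, *Derived Algebraic Geometry XIII: Rational and $p$-adic homotopy theory*, 2011.
- [M1] M. Mandell, *$E_\infty$ algebras and $p$-adic homotopy theory*, Topology 40 (2001).
- [M2] M. Mandell, *Cochains and homotopy type*, Publ. Math. IHÉS 103 (2006).
- [MR] S. Martínez Alberga, M. Rivera, *Equivariant homotopy theory via simplicial coalgebras*, arXiv:2410.04688.
- [MV] F. Morel, V. Voevodsky, *$\mathbb A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999).
- [Ra] G. Raptis, *Simplicial presheaves of coalgebras*, Algebr. Geom. Topol. 13 (2013).
- [RR] G. Raptis, M. Rivera, *The simplicial coalgebra of chains under three different notions of weak equivalence*, arXiv:2206.06335.
- [RWZ] M. Rivera, F. Wierstra, M. Zeinalian, *The simplicial coalgebra of chains determines homotopy types rationally and one prime at a time*, Trans. Amer. Math. Soc. 375 (2022); arXiv:2006.05362.
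- [RZ] M. Rivera, M. Zeinalian, *Cubical rigidification, the cobar construction, and the based loop space*, Algebr. Geom. Topol. 18 (2018); arXiv:1612.04801.
- [Ste] M. Stelzer, *Pointed integral coalgebras and $R$-local homotopy theory*, arXiv:2604.00713.
- [Str] K. Strong, *Strictification of ∞-groupoids is comonadic*, arXiv:2405.04780.
- [Sw] M. Sweedler, *Hopf Algebras*, Benjamin, 1969.
- [To] B. Toën, *Le problème de la schématisation de Grothendieck revisité*, Épijournal Géom. Algébrique 4 (2020).
- [Yu] A. Yuan, *Integral models for spaces via the higher Frobenius*, J. Amer. Math. Soc. 36 (2023).
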